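# Local uniformization in dimension $d$ and characteristic $p>(d+1)!$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every valuation of a $d$-dimensional function field over a perfect field of characteristic $p>(d+1)!$ admits local uniformization, with no extension of the function field. Any finite set of functions can be made monomial at the same time.

## 1. Introduction

Throughout, $k$ is a perfect field of characteristic $p>0$. A *function field* is a finitely generated extension of $k$, and its *dimension* is its transcendence degree. All valuations are trivial on $k$.

Zariski [Za] proved local uniformization in characteristic zero. In characteristic $p$ it is known in the following situations.

* In dimension two [Ab56] and dimension three. Abhyankar [Ab66] treated threefolds for $p>5$, and Cossart and Piltant [CP] for all $p$.
* In any dimension, for Abhyankar valuations, and for function fields lying in the completion of an Abhyankar subfield (Knaf and Kuhlmann [KK05, KK09]).
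* After a finite extension of the function field [dJ, KK09]. Temkin [Te13] showed that the extension can be taken purely inseparable.
* When $p$ is large in terms of the embedding dimension and the degrees of defining equations [Ek, BGMW].

There are also conditional results which assume the absence of defect [CM, SS]. Knaf and Kuhlmann [KK26] record the problem as open in dimensions above three. A recent preprint [Ti] announces resolution of singularities in all characteristics. I have not verified it and do not use it.

We prove local uniformization in every dimension, under a bound on $p$ that depends only on the dimension.

**Theorem 1.1.** *Let $F$ be a function field of dimension $d$, and assume $p>(d+1)!$. Let $v$ be any valuation of $F$, and let $\Sigma$ be a finite set of nonzero elements of its valuation ring $\mathcal O_v$. Then $v$ has a centre on a smooth affine $k$-variety with function field $F$, such that all elements of $\Sigma$ are units times monomials in one regular system of parameters at the centre.*

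**Corollary 1.2.** *Under the same assumptions:*

1. *$\mathcal O_v$ is a filtered union of smooth $k$-algebras.*
2. *(Elimination of ramification.) $F$ has a transcendence basis $x$ such that $F$ lies in the absolute inertia field of $k(x)$.*
3. *For every $k$-variety $X$ of dimension $d$ there are finitely many birational morphisms $X_i\to X$, with $X_i$ smooth, such that every valuation of $k(X)$ with a centre on $X$ has a centre on some $X_i$.*

The cases $p\le(d+1)!$, imperfect ground fields and global resolution are not settled here.

**Outline.** It suffices to treat valuations of rank one. A degree count shows that $F$ is tamely ramified over a rational function field (§6). The rational case is then deduced from the theorem in dimension $d-1$ (§5). For this we show that a tube around the zero set of a key polynomial is a disc over a deformed copy of its function field (§4). That step needs derivations to be bounded. When boundedness is not available, a Jacobian estimate shows that Hensel's lemma provides the disc instead. Sections 2 and 3 turn these analytic statements into birational ones.

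The degree count is a variant of Albanese's method (see [Ab66, Cu]), applied to a degeneration in the spirit of Teissier [Tei]. The induction on dimension follows [KK09, Te13]. The polynomials in §4 are key polynomials in the sense of MacLane and Vaquié, and the Frobenius iteration there is the one behind Cohen's coefficient fields. The use of almost optimal $p$-bases and of norms of volume forms is inspired by [GR, Te16].

Besides standard commutative algebra and ramification theory, we use two theorems.

**Stability theorem** [Ku]. A function field with a valuation for which Abhyankar's inequality is an equality is defectless. Its value group and residue field are finitely generated.

**Reduction to rank one** [NS, Theorem 1.2]. Consider a class of noetherian local domains closed under quotients by primes, localizations and local birational extensions essentially of finite type. Suppose that along every rank one valuation centred on a ring in the class, local blowings up make the ring regular and any given finite subset monomial. Then the same holds along valuations of any rank.

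## 2. Charts

In §§2–6, a *valued function field* $F$ carries a nontrivial non-archimedean absolute value, trivial on $k$. Its completion is $\widehat F$ and its valuation ring is $\mathcal O_F$. Let $a(F)$ be the rational rank of $|F^\times|$ plus the transcendence degree of the residue field. Then $a(F)\le\dim F$, and $F$ is called *Abhyankar* if equality holds.

For a complete valued field $K$ and $r\in\mathbb R_{>0}^n$, $n\ge0$, put
$$K\{Y/r\}=\Big\{\sum c_\alpha Y^\alpha:\ |c_\alpha|r^\alpha\to0\Big\},\qquad \Big\|\sum c_\alpha Y^\alpha\Big\|=\max|c_\alpha|r^\alpha .$$
This norm is multiplicative. The units are the elements $c(1+g)$ with $c\in K^\times$ and $\|g\|<1$.

A subring of $T=K\{Y/r\}$ is *full* if it is closed and contains the inverse of each of its elements that is a unit of $T$. A subring $A$ *generates* $T$ if no proper full subring contains it. Equivalently, $A[(A\cap T^\times)^{-1}]$ is dense in $T$.

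**Lemma 2.1.** *Let $P\in T[X]$, $b\in T$ and $\eta>0$, and write $P(b+U)=\sum c_jU^j$. Suppose that $c_1\in T^\times$, that $\|c_0\|\le\|c_1\|\eta$, and that $\|c_j\|\eta^j<\|c_1\|\eta$ for $j\ge2$. Then $P$ has exactly one root $\zeta$ with $\|\zeta-b\|\le\eta$. A full subring contains $\zeta$ if it contains the coefficients of $P$ and some $b'$ with $\|b'-b\|\le\eta$.*

*Proof.* The element $P'(b')$ is a unit, and $X\mapsto X-P(X)/P'(b')$ is a contraction of the ball of radius $\eta$ about $b$. Iterate it starting from $b'$. ∎

Let $D\subset T$ be a dense subring containing a nontrivially valued subfield $K_0$ of $K$. A *nondegenerate zero over $D$* is a zero $w\in T^m$ of a system $\mathbf P\in D[W_1,\dots,W_m]^m$ whose Jacobian matrix $\mathbf P'(w)$ is invertible over $T$. An element of $T$ is *étale over $D$* if it is a coordinate of such a zero.

By concatenating systems, finitely many étale elements occur among the coordinates of a single nondegenerate zero. By adding one variable and one equation, sums and products of étale elements are étale, and so are inverses of étale units.

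**Lemma 2.2.** *Let $w$ and $\mathbf P$ be as above. For every sufficiently small $c\in K_0^\times$ there are $w^0\in D^m$ and $G\in M_m(D)$ with $\det G\neq0$ such that $u=(w-w^0)/c$ has norm $<1$ and*
$$c^{-1}G\,\mathbf P(w^0+cU)=U-\Delta(U),$$
*where all coefficients of $\Delta\in D[U]^m$ have norm $<1$. In particular, $u$ is the unique fixed point of $\Delta$ in the closed unit ball.*

*Proof.* Choose $G$ with $\|G\mathbf P'(w)-1\|<1$, and $w^0$ with $\|w-w^0\|\le|c|^2$. On the left side, the constant term and the terms of degree at least two are $O(|c|)$. The linear term is $G\mathbf P'(w)+O(|c|^2)$. ∎

A *model* of $F$ is a finitely generated $k$-subalgebra with fraction field $F$.

**Definition 2.3.** A *chart* of a model $A$ consists of an algebra $T=\widehat L\{Y/r\}$ in $n$ variables, where $L$ is an Abhyankar valued function field with $\dim L+n=\dim F$, and of $k$-algebra maps
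$$A\xrightarrow{\ \varphi\ }T\xrightarrow{\ \mathrm{ev}\ }\widehat F .$$
We require that the composite is the inclusion, that $|\mathrm{ev}(g)|\le\|g\|$ for all $g$, and that $\varphi(A)$ generates $T$. We say that $F$ *satisfies (U)* if every model has a chart.

We use three remarks freely.

* If $f\in A^\times$, then $\|\varphi(f)\|=|f|$. To see this, apply the inequality for $\mathrm{ev}$ to $f$ and $f^{-1}$. For the same reason $\mathrm{ev}$ is isometric on $\widehat L$.
* A chart of $A[1/h]$ restricts to a chart of $A$. A chart of $A$ extends to $A[1/h]$ if $\varphi(h)$ is a unit.
* Any two models have a common localization. So it is enough to check (U) on the localizations $A[1/h]$ of one model.

An Abhyankar field satisfies (U), with $T=\widehat F$.

**Proposition 2.4.** *If $F$ satisfies (U), then the conclusion of Theorem 1.1 holds for its valuation.*

*Proof.* Choose a smooth model $A$ with $\Omega_{A/k}$ free and $\Sigma\subset A^\times$, and choose a chart of $A$. After rescaling the $Y_j$ we may assume that all $r_j<1$.

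Choose a transcendence basis $s_1,\dots,s_e$ of $L$ as follows. The values $|s_1|,\dots,|s_q|$ form a basis of $|L^\times|$. The remaining $s_i$ have value $1$, and their residues form a separating transcendence basis of the residue field. Put $L_0=k(s)$.

By the stability theorem, $\widehat L/\widehat L_0$ is unramified. It therefore has an orthonormal basis $1,\zeta,\dots,\zeta^{m-1}$, where $\zeta$ is a root of a monic $H\in\mathcal O_{L_0}[X]$ of degree $m$ with $|H'(\zeta)|=1$.

*Step 1: we may assume that $s_i,Y_j\in\varphi(A)$.* Let $0<\theta<1$. Suppose that $s_i',Y_j'\in T$ satisfy $\|s'_i-s_i\|\le\theta|s_i|$ and $\|Y_j'-Y_j\|\le\theta r_j$.

The monomials in $s$ are orthogonal over $k$. Hence the substitution $\tau:s\mapsto s'$ satisfies $\|\tau f-f\|\le\theta|f|$ on $k[s]$, and it extends to $\widehat L_0$ with the same bound. Lemma 2.1 extends it to $\zeta$, with $\|\tau\zeta-\zeta\|\le\theta$. Setting $\tau Y_j=Y'_j$ gives an endomorphism of $T$ with $\|\tau-1\|\le\theta$, which is therefore an isometric automorphism.

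Since $\varphi(A)$ generates $T$, we can take $s',Y'$ in $\varphi(A)$ after localizing $A$. Replace $\varphi,\mathrm{ev}$ by $\tau^{-1}\varphi,\mathrm{ev}\,\tau$. Write $s_i,y_j\in A$ for the elements that now map to $s_i,Y_j$.

*Step 2: $\varphi(A)$ is étale over $D=L_0[\zeta][Y]$.* The derivations $\partial/\partial s_i$ and $\partial/\partial Y_j$ act continuously on $T$. They define a $T$-linear map $\Omega_{A/k}\otimes_AT\to T^{\dim F}$ which sends $ds_i,dy_j$ to the standard basis. So the determinant of $(ds,dy)$ in a basis of $\Omega_{A/k}$ maps to a unit of $T$.

After inverting this determinant, $A$ is étale over $k[s,y]$. An étale algebra has a presentation by a square system with invertible Jacobian [St, Tag 00U9]. This proves the claim.

*Step 3: the regular local ring.* For $f\in\Sigma$, the element $\varphi(f)$ is a unit. So we can write
$$\varphi(f)=s^{\beta_f}(c_f+g_f),$$
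where $s^{\beta_f}$ is a Laurent monomial in $s_1,\dots,s_q$, the element $c_f\in\mathcal O_{L_0}[\zeta]$ has value $1$, and $\|g_f\|<1$.

Take a nondegenerate zero $w$ whose coordinates include generators of $\varphi(A)$ and all the $g_f$. Apply Lemma 2.2 with $c\in L_0$, $|c|<1$. Consider $c$, the coefficients of $\Delta$, and the coordinates of $w^0$ corresponding to the $g_f$. They all have norm $<1$. Each is thus a finite sum of terms $b\zeta^iY^\alpha$ with $b\in L_0$ and $|by^\alpha|<1$.

Given finitely many Laurent monomials of value $<1$ in $s_1,\dots,s_q,y_1,\dots,y_n$, there is a basis $z$ of the group of these Laurent monomials, with all $|z_i|\le1$, in which the given ones have nonnegative exponents. To find it, take a complete regular fan on whose cones the given exponent vectors have constant sign, and dualize a maximal cone containing the weight vector $-\log|\cdot|$.

The field $k_0=k(s_{q+1},\dots,s_e)$ is trivially valued. Let $R_0$ be the local ring of $k_0[z]$ at the centre of the valuation. It is regular. The $z_i$ of value $<1$ are part of a regular system of parameters, and the other $z_i$ are units.

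Every element of $L_0^\times$ has the form $s^\gamma b_1/b_2$, where each $b_i$ is an element of $k_0^\times$ plus a $k_0$-combination of monomials of value $<1$. We can therefore choose $z$ so that:

* the coefficients of $H$ and of the $c_f$ lie in $R_0$;
* the elements $by^\alpha$ above lie in the maximal ideal of $R_0$;
* each $s^{\beta_f}$ is a monomial in $z$ with nonnegative exponents.

Let $R'$ be the localization of $R_0[X,U]/(H(X),\,U-\Delta(U))$ at the centre determined by $X\mapsto\mathrm{ev}(\zeta)$ and $U\mapsto\mathrm{ev}(u)$. Here $\zeta,Y$ are replaced by $X,y$ in $\Delta$. The Jacobian is a unit, so $R'$ is local étale over $R_0$. It is a regular domain, algebraic over $R_0$, and so it embeds in $\widehat F$. Its fraction field contains $F$. Each $f/s^{\beta_f}$ lies in $R'$ and has value $1$, so it is a unit of $R'$.

Let $R$ be the local ring, at the centre, of the normalization of $R_0$ in $F$. The inclusion $R\subset R'$ is unramified and $R$ is normal, so it is étale [SGA1, I.9.5]. By faithful flatness, $R$ is regular, a regular system of parameters of $R_0$ is one of $R$, and $R'\cap F=R$. Hence $f/s^{\beta_f}\in R^\times$. As $k$ is perfect, $R$ is a local ring of a smooth affine variety. ∎

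## 3. Constructing charts

The next proposition replaces a disc over a field satisfying (U) by a chart. That field need not be a subfield of $F$.

**Proposition 3.1.** *Let $E$ satisfy (U). Let $B=\widehat E\{Z/r\}$, in $n\in\{0,1\}$ variables, with $\dim E+n=\dim F$. Let $A$ be a model of $F$. Suppose that its inclusion in $\widehat F$ factors through $k$-algebra maps $\psi:A\to B$ and $B\to\widehat F$, the second of norm at most $1$. Assume that:*

1. *$\psi(A)$ generates $B$;*
2. *every element of $\psi(A)$ is étale over $E[Z]$;*
3. *$\psi(A)$ contains a separating transcendence basis $t$ of $E$.*

*Then $A$ has a chart.*

*Proof.* We write the proof for $n=1$. For $n=0$, omit $Z$, $r$ and $z'$.

Write $E=k(t,b)$, where $b$ is a simple root of $P\in k[t][X]$. Choose $\eta>0$ so small that Lemma 2.1 applies to $P$ at $b$. By (1), after localizing $A$ there are $b',z'\in A$ with
$$\|\psi(b')-b\|\le\eta,\qquad\|\psi(z')-Z\|<r.$$
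By (2) there is a nondegenerate zero $w$, of a system $\mathbf P$ over $E[Z]$, whose coordinates include these two differences and generators of $\psi(A)$. Apply Lemma 2.2 with $|c|<\min(\eta,r)$.

Choose a model $A_0=k[t,b][1/h]$ of $E$ in which the following are units: the element $c$, the nonzero coefficients in $E$ of $\mathbf P,G,w^0,\Delta$, and the nonzero Taylor coefficients of $P$ at $b$. Take a chart $(T_0,\varphi_0,\mathrm{ev}_0)$ of $A_0$ and put $T=T_0\{Z/r\}$. Extend the two maps coefficientwise to
$$A_0[Z]\xrightarrow{\ \varphi_0\ }T\xrightarrow{\ \mathrm{ev}_0\ }B.$$
The map $\varphi_0$ preserves the norms of all the data just listed.

It follows that $\varphi_0(\Delta)$ has a fixed point $u'$ in the closed unit ball of $T^m$. By uniqueness, $\mathrm{ev}_0(u')=u$. Since $T$ is a domain and $\det G\ne0$, the vector $w'=\varphi_0(w^0)+\varphi_0(c)u'$ is a zero of $\varphi_0(\mathbf P)$. It satisfies $\mathrm{ev}_0(w')=w$.

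The zeros $w'$ and $w$ define primes $\mathfrak p'\subset\mathfrak p$ of $A_0[Z][W]/(\mathbf P)$, both lying over the zero ideal of $A_0[Z]$. This algebra is étale over $A_0[Z]$ at $\mathfrak p$, so $\mathfrak p'=\mathfrak p$. Hence $\mathrm{ev}_0$ maps $\varphi_0(A_0)[Z,w']$ isomorphically onto $A_0[Z,w]$, which contains $\psi(A)$. Composing $\psi$ with the inverse gives $\varphi:A\to T$ with $\mathrm{ev}_0\varphi=\psi$. The formula for $w'$ shows that
$$\|\varphi(b')-\varphi_0(b)\|\le\eta,\qquad\|\varphi(z')-Z\|<r.$$

Let $C$ be a full subring of $T$ containing $\varphi(A)$. It contains $\varphi_0(t)$ by (3), and then $\varphi_0(b)$ by Lemma 2.1. So it contains $\varphi_0(A_0)$, and hence $T_0$. The substitution $Z\mapsto\varphi(z')$ differs from the identity by an operator of norm $<1$, so $T_0[\varphi(z')]$ is dense in $T$. Thus $C=T$, and $A\to T\to B\to\widehat F$ gives a chart. ∎

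A finite extension of complete fields is *tame* if it has degree prime to $p$ over its maximal unramified subextension.

**Proposition 3.2.** *Let $F/F_0$ be a finite separable extension of valued function fields, with $\widehat F/\widehat F_0$ tame. If $F_0$ satisfies (U), so does $F$.*

*Proof.* First suppose that $F=F_0(z)$, where $z\neq0$ has minimal polynomial $P=X^m+\sum a_iX^{m-i}$ and
$$|a_i|\le|z|^i,\qquad|P'(z)|=|z|^{m-1}.\tag{3.1}$$
It suffices to treat the models $A_0[z]$, where $A_0$ is a model of $F_0$ in which the nonzero $a_i$ are units.

Take a chart $\varphi_0:A_0\to T_0=\widehat L\{Y/r\}$, and view $\widehat L$ inside $\widehat F_0$ by means of $\mathrm{ev}$. Since each nonzero $\varphi_0(a_i)$ is a unit, there are $c_i\in L$ and $0<\theta<1$ with $\|\varphi_0(a_i)-c_i\|\le\theta|z|^i$. Put $P_0=X^m+\sum c_iX^{m-i}$ and $\eta=\theta|z|$.

By Lemma 2.1, $P_0$ has a root $z_0\in\widehat F$ within $\eta$ of $z$. The field $L'=L(z_0)$ is Abhyankar, and $\mathrm{ev}$ extends to $T=\widehat{L'}\{Y/r\}=T_0[z_0]$. By the same lemma, $\varphi_0(P)$ has a root $\zeta\in T$ within $\eta$ of $z_0$, and $\mathrm{ev}(\zeta)=z$. Extend $\varphi_0$ by $z\mapsto\zeta$. A full subring containing $T_0$ and $\zeta$ contains $z_0$, by Lemma 2.1 applied to $P_0$. So we have a chart.

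In general, $\widehat F/\widehat F_0$ is an unramified extension followed by extractions of roots of prime orders different from $p$. Each step has a generator satisfying (3.1). Approximating the minimal polynomials successively and using Krasner's lemma, we obtain a dense subfield $E\subset\widehat F$ which is reached from $F_0$ by steps of the kind just treated. So $E$ satisfies (U), and $E/F_0$ is finite separable.

Now apply Proposition 3.1 with $n=0$ and $B=\widehat E=\widehat F$, to any model of $F$ containing a separating transcendence basis of $F_0$. Condition (2) holds because the elements of $F$ are separable algebraic over $E$. ∎

## 4. Tubes are discs

Let $E\subset E(x)$ be valued function fields, with $x$ transcendental over $E$. Extend the absolute value to an algebraic closure. For $f\in E[x]$ write $f(x+U)=\sum f_jU^j$ and put
$$|f|_r=\max_j|f_j|\,r^j .$$
This norm is multiplicative. If $f=c\prod(x-a_i)$, then $|f|_r=|c|\prod\max(r,|x-a_i|)$. Put $r_0=\inf_{a\in\overline E}|x-a|$. Then $|f|_r$ decreases to $|f|$ as $r$ decreases to $r_0$.

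Fix $r>r_0$. Let $Q\in E[x]$ be monic of least degree $m$ among the polynomials having a root $a$ with $|x-a|<r$. Such a $Q$ is irreducible. We take it separable, replacing it by $Q+cx$ with $c\ne0$ small if necessary. Put $E'=E(a)$. For $b\in E'$, let $\ell(b)\in E[x]$ be the polynomial of degree $<m$ with value $b$ at $a$.

Let $|x-a|\le r'\le r$. By minimality of $m$ we have $|\ell(b)|=|\ell(b)|_{r'}=|b|$. Also $|f(a)|\le|f|_{r'}$ for every $f$. So division by $Q$ leaves a remainder of norm at most $|f|_{r'}$, and by induction
$$\Big|\sum_j\ell(b_j)Q^j\Big|_{r'}=\max_j|b_j|\,|Q|_{r'}^j .\tag{4.1}$$
Now let $r'<r$, and put $\theta=|Q|_{r'}/|Q|_r$. Then $\theta<1$, and
$$|f|_{r'}\le\theta^j|f|_r\qquad\text{whenever }Q^j\text{ divides }f.\tag{4.2}$$
Let $B_{r'}$ be the completion of $E[x]$ for $|\cdot|_{r'}$. There is a natural map $B_{r'}\to\widehat{E(x)}$ of norm at most $1$.

Call a valued function field *bounded* if all its $k$-derivations are bounded operators. For $\lambda>1$, a *$\lambda$-basis* is a separating transcendence basis $t$ such that each $t_i\,\partial/\partial t_i$ has norm at most $\lambda$.

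**Lemma 4.1.** *If $E$ is bounded, then $E'$ has a $\lambda$-basis for every $\lambda>1$.*

*Proof.* On polynomials of degree $<m$, the norm $|\cdot|_r$ is equivalent to the maximum of the values of the coefficients. So the absolute value of $E'=\bigoplus_{i<m}Ea^i$ is equivalent to the maximum norm. Derivations of $E$ therefore extend to bounded derivations of $E'$. These span all derivations of $E'$, because $E'/E$ is separable.

Let $n=\dim E$ and fix a nonzero $n$-form $\omega$ of $E'$. The numbers
$$|(d\log t_1\wedge\dots\wedge d\log t_n)/\omega|,\qquad t_i\in E'^\times,$$
are bounded. Choose $t$ within a factor $\lambda$ of their supremum. Then $t$ is a separating transcendence basis, and Cramer's rule gives $|t_i\,\partial b/\partial t_i|\le\lambda|b|$ for all $b$. ∎

**Proposition 4.2.** *Let $\lambda>1$ be sufficiently close to $1$, and let $t$ be a $\lambda$-basis of $E'$. There is an isometric isomorphism of $k$-algebras*
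$$\widehat{E'}\{Z/|Q|_{r'}\}\xrightarrow{\ \sim\ }B_{r'},\qquad t_i\mapsto\ell(t_i),\quad Z\mapsto Q.$$
*Every $f\in E[x]$ with no root at distance $<r$ from $x$ is a unit of $B_{r'}$.*

The isomorphism is usually not $E$-linear.

*Proof.* Let $n=\dim E$ and $C=\lambda^{n(p-1)}$. We require that $\theta_1:=\theta C^p<1$.

We have $E'=\bigoplus_{0\le\alpha_i<p}E'^{\,p}t^\alpha$. The projection onto the summand of index $\alpha$ is
$$\prod_i\big(1-(t_i\,\partial/\partial t_i-\alpha_i)^{p-1}\big),$$
which has norm at most $C$. Iterating, each $b\in E'$ has a unique expansion
$$b=\sum_{0\le\alpha_i<p^j}b_\alpha^{p^j}t^\alpha,\qquad|b_\alpha^{p^j}t^\alpha|\le C^{1+p+\dots+p^{j-1}}|b|\le C^{p^j}|b| .$$
Define additive maps $\sigma_j:E'\to E[x]$ by
$$\sigma_j(b)=\sum_\alpha\ell(b_\alpha)^{p^j}\prod_i\ell(t_i)^{\alpha_i}.$$
They fix $k$, and they satisfy $\sigma_0=\ell$, $\sigma_j(t_i)=\ell(t_i)$ and $|\sigma_j(b)|_r\le C^{p^j}|b|$.

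Since $E'/k(t)$ is separable algebraic, the $Q$-adic completion of $E[x]$ has a coefficient field embedding $\sigma_\infty$ of $E'$ over $k$ with $\sigma_\infty(t_i)=\ell(t_i)$. From $\ell\equiv\sigma_\infty \bmod Q$ we get $\sigma_j\equiv\sigma_\infty \bmod Q^{p^j}$. So $Q^{p^j}$ divides both $\sigma_{j+1}(b)-\sigma_j(b)$ and $\sigma_j(b)\sigma_j(b')-\sigma_j(bb')$. By (4.2),
$$|\sigma_{j+1}(b)-\sigma_j(b)|_{r'}\le\theta_1^{p^j}|b|,\qquad|\sigma_j(b)\sigma_j(b')-\sigma_j(bb')|_{r'}\le\theta_1^{p^j}|bb'| .$$
Thus the $\sigma_j$ converge to a $k$-algebra map $\sigma:E'\to B_{r'}$ with $|\sigma(b)-\ell(b)|_{r'}\le\theta_1|b|$.

By (4.1), the map $\sum b_jZ^j\mapsto\sum\ell(b_j)Q^j$ extends to an additive isometric bijection of the completions. The ring map $\sum b_jZ^j\mapsto\sum\sigma(b_j)Q^j$ differs from it by an operator of norm at most $\theta_1$. So it too is an isometric bijection.

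If $f$ has no root at distance $<r$ from $x$, then $|f|_r=|f(a)|$. Applying (4.2) to $f-\ell(f(a))$ gives $|f-\sigma(f(a))|_{r'}\le\theta_1|f(a)|$. Hence $f$ is a unit. ∎

## 5. Rational function fields

Let $F=k(x_1,\dots,x_d)$ be a valued function field of dimension $d$, with $|x_1|\neq1$. For a polynomial $f$, write
$$f(x_1+U_1,\dots,x_d+U_d)=\sum f_\alpha U^\alpha,\qquad\|f\|_\rho=\max_\alpha|f_\alpha|\,\rho^{|\alpha|}.$$
Extend $\|\cdot\|_\rho$ multiplicatively to $F$. Call $(x_1,\dots,x_n)$ *rigid* if $\|\cdot\|_\rho=|\cdot|$ on $k(x_1,\dots,x_n)$ for some $\rho>0$. The same then holds for all smaller $\rho$.

We have the Cauchy estimate
$$|\partial f/\partial x_i|\le\|f\|_\rho/\rho\tag{5.1}$$
for polynomials $f$, and hence for fractions whose denominator $h$ satisfies $\|h\|_\rho=|h|$. In particular, a rigid tuple generates a bounded field. The element $x_1$ by itself is rigid, since its powers have distinct values.

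**Lemma 5.1.** *Assume $p>d$. Then at least one of the following holds.*

1. *The tuple $(x_1,\dots,x_d)$ is rigid.*
2. *For arbitrarily small $\rho>0$ there are a polynomial $P$ over $k$ and an index $i$ such that*
$$P(x_1,\dots,x_i+U,\dots,x_d)=\sum c_jU^j,\qquad|c_j|\rho^j<|c_1|\rho\quad\text{for all }j\neq1 .$$

*Proof.* Suppose that no such $P$ and $i$ exist for any $\rho\le\rho_0$.

*Step 1.* We claim that for every polynomial $f$ and all $\rho'<\rho\le\rho_0$,
$$\|f\|_{\rho'}\le\max\big(|f|,\ (\rho'/\rho)^p\|f\|_\rho\big).\tag{5.2}$$
The function $\log\rho\mapsto\log\|f\|_\rho$ is convex and piecewise linear, with nonnegative integer slopes. It equals $\log|f|$ where the slope is $0$. So it suffices to exclude a slope $j$ with $0<j<p$ below $\rho_0$.

At an interior point of an interval with slope $j$, only terms of total degree $j$ attain the maximum. Let $f_\beta U^\beta$ be one of them, choose $i$ with $\beta_i>0$, and put $P=\partial^{\beta-e_i}f$. Since $\beta!\neq0$ in $k$, the term in $U_i$ of the expansion of $P$ has size $\|f\|_\rho\,\rho^{1-j}$. Every term of total degree other than $1$ is strictly smaller. This contradicts our assumption and proves (5.2).

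*Step 2.* Suppose that (1) fails. Take $n\ge2$ minimal such that $(x_1,\dots,x_n)$ is not rigid. Put $E=k(x_1,\dots,x_{n-1})$ and $x=x_n$. Shrink $\rho_0$ so that $\|\cdot\|_{\rho_0}=|\cdot|$ on $E$. Then $E$ is bounded, and (5.1) and (5.2) hold on $E[x]$ for $\rho\le\rho_0$.

Use the notation of §4. Let $J$ denote the Jacobian determinant with respect to $x_1,\dots,x_n$, and put
$$M(r)=\sup\Big\{\frac{|J(f_1,\dots,f_n)|}{|f_1|_r\cdots|f_n|_r}:\ f_i\in E[x]\setminus0\Big\}\in(0,\infty].$$
This is a nonincreasing function of $r$. We claim that for $r,Q,a,r',\theta$ as in §4,
$$M(r)\le\theta M(r').\tag{5.3}$$

Take $r'<r''<r$, and apply Lemma 4.1 and Proposition 4.2 at the radius $r''$. The derivations $D_i=t_i\,\partial/\partial t_i$ for $i<n$, and $D_n=\partial/\partial Z$, then act on $B_{r''}$. Their norms are at most $\lambda$ and $1/|Q|_{r''}$ respectively. The chain rule gives $\det(D_if_j)=J(f)\det(D_ix_j)$. Comparing this with the case $f=(\ell(t),Q)$, we get
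$$J(f)\prod_{i<n}\ell(t_i)=J(\ell(t),Q)\,\det(D_if_j).$$
Map this identity to $\widehat F$, and use $|J(\ell(t),Q)|\le M(r')\,|Q|_{r'}\prod|t_i|$. We obtain
$$M(r)\le M(r'')\le\lambda^{n-1}M(r')\,|Q|_{r'}/|Q|_{r''}.$$
Letting $\lambda\to1$ and then $r''\to r$ proves (5.3).

*Step 3.* Fix $r_1>\max(|x|,\rho_0)$. Then $\|\cdot\|_{\rho_0}\le|\cdot|_{r_1}$ on $E[x]$. Put $c=M(r_1)\rho_0^p$, which is positive, and finite by (5.1). Call $r\in(r_0,r_1]$ *good* if there is $\rho\in(0,\rho_0]$ such that
$$\|f\|_\rho\le|f|_r\ \text{ for all }f\in E[x],\qquad M(r)\rho^p\ge c.\tag{5.4}$$
Thus $r_1$ is good. By (5.1), the first condition implies $M(r)\le\rho^{-n}$. Since $p>n$, every $\rho$ satisfying (5.4) obeys
$$\rho\ge\rho_*:=c^{1/(p-n)}>0 .$$

If $r$ is good, so is some smaller radius. Indeed, choose $Q,a$ for $r$, take $|x-a|<r'<r$, and put $\rho'=\theta^{1/p}\rho$. By (5.2),
$$\|Q\|_{\rho'}\le\max(|Q|,\theta|Q|_r)=|Q|_{r'}.$$
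Also $\|\ell(b)\|_{\rho'}\le|\ell(b)|_r=|b|$. So (4.1) gives the first condition of (5.4) for $(r',\rho')$, and (5.3) gives the second.

If good radii decrease to a limit $r>r_0$, then $r$ is good. To see this, pass to a subsequence along which the corresponding $\rho$ converge in $[\rho_*,\rho_0]$. Then use the continuity of both norms in the radius and the monotonicity of $M$.

Hence the infimum of the good radii is $r_0$. It follows that $\|f\|_{\rho_*}\le|f|$ for all $f\in E[x]$. So $(x_1,\dots,x_n)$ is rigid, a contradiction. ∎

**Proposition 5.2.** *Assume $p>d\ge2$, and assume that all valued function fields of dimension $d-1$ satisfy (U). If $a(k(x_1,\dots,x_{d-1}))=a(F)$, then $F$ satisfies (U).*

*Proof.* We construct a chart of $A=k[x_1,\dots,x_d][1/g]$ for every nonzero polynomial $g$, using Proposition 3.1.

*Case 1: $(x_1,\dots,x_d)$ is rigid.* Put $E=k(x_1,\dots,x_{d-1})$, which is bounded, and $x=x_d$. As $a(E)=a(F)$, the fields $\overline E$ and $\overline E(x)$ have the same value group and residue field. Every approximation of $x$ by an element of $\overline E$ can therefore be improved, so the infimum $r_0$ is not attained. Choose $r>r_0$ such that $g\in E[x]$ has no root at distance $<r$ from $x$.

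Proposition 4.2 gives a map
$$\psi:E[x][1/g]\longrightarrow B_{r'}\cong\widehat{E'}\{Z/|Q|_{r'}\}$$
with dense image. Let $h\in k[x_1,\dots,x_{d-1}]$ be a common denominator of $Q$ and the $\ell(t_i)$, and replace $A$ by $A[1/h]$. A full subring containing $\psi(A)$ contains $\psi(E[x])$, and $t_i=\psi(\ell(t_i))$. So conditions (1) and (3) of Proposition 3.1 hold, for the field $E'$.

For condition (2), observe that $(\psi(x_1),\dots,\psi(x_d))$ is a zero of the system
$$(h\ell(t_i))(W)-t_i\,h(W)\quad(i<d),\qquad(hQ)(W)-Z\,h(W)$$
over $E'[Z]$. Its Jacobian matrix at this zero is the unit $\psi(h)$ times the image under $\psi$ of the Jacobian matrix of $(\ell(t),Q)$. By the chain rule, that image has as inverse the matrix of derivatives of the $\psi(x_j)$ with respect to $(t,Z)$. So the zero is nondegenerate, and (2) follows.

*Case 2: alternative (2) of Lemma 5.1 holds.* Choose $\rho,P,i$ as in that alternative, with $\rho$ so small that $\rho<\min_j|x_j|$ and $|g_\alpha|\rho^{|\alpha|}<|g|$ for all $\alpha\ne0$. Put $E=k(x_j:j\ne i)$.

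By Lemma 2.1, $P$, viewed as a polynomial in one variable over $E$, has a simple root $a\in\widehat F$ with $|a-x_i|\le\rho$. Expanding at $a$ instead of $x_i$, the linear term of $P$ and the constant term of $g$ still dominate strictly at radius $\rho$. The field $E'=E(a)$ is separable over $E$ and has dimension $d-1$. It is nontrivially valued, because $|a|=|x_i|$ and $|x_1|\neq1$.

Put $B=\widehat{E'}\{Z/\rho\}$. Define $\psi$ by $x_i\mapsto a+Z$ and $x_j\mapsto x_j$ for $j\neq i$, and map $B$ to $\widehat F$ by $Z\mapsto x_i-a$. Then $\psi(g)$ is a unit, and conditions (2) and (3) are clear. A full subring containing $\psi(A)$ contains $E$ and $a+Z$. It contains $a$ by Lemma 2.1, and hence it contains the dense subring $E'[Z]$. This is condition (1). ∎

## 6. A tame projection

**Proposition 6.1.** *Let $F$ be a valued function field of dimension $d$, with $e=a(F)<d$. Assume $p>(d+1)!$. Then $F$ has a separating transcendence basis $x_1,\dots,x_d$ such that $|x_1|\ne1$, $a(k(x_1,\dots,x_e))=e$, and $\widehat F$ is tame over the completion of $k(x_1,\dots,x_d)$.*

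*Proof.* Put $\delta=d-e$, and let $q\ge1$ be the rational rank of $|F^\times|$.

*Step 1: a degeneration.* Let $V\subset F$ be a finite-dimensional $k$-subspace containing $1$, field generators of $F$, $q$ elements with independent values, and $e-q$ elements of value $1$ with algebraically independent residues. Let $W=V^m$ be the span of the $m$-fold products, and put $N+1=\dim W$. Then $W$ defines a projective variety $X\subset\mathbb P^N$ with function field $F$. Let $D$ be its degree.

The Hilbert polynomial of $\bigoplus V^m$ shows that $D/(N+1)\to d!$ as $m\to\infty$. Fix $m$ with
$$(d+1)D/(N+1)<(d+1)!+1.\tag{6.1}$$

Choose a basis $f_0=1,f_1,\dots,f_N$ of $W$ adapted to the filtration by absolute value, so that
$$\Big|\sum c_if_i\Big|=\max_{c_i\ne0}|f_i|\qquad(c_i\in k).\tag{6.2}$$
Give the $i$-th homogeneous coordinate the multiplicative weight $|f_i|$. Let $X_0\subset\mathbb P^N$ be the subscheme defined by the parts of largest weight of all homogeneous equations of $X$. It has the same Hilbert polynomial as $X$, hence dimension $d$ and degree $D$.

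Let $M_0=\{\alpha\in\mathbb Z^N:|f^\alpha|=1\}$. Since $\mathbb Z^N/M_0$ is torsion-free, we can write $\mathbb Z^N=M_0\oplus\mathbb Z^q$. Let $s_1,\dots,s_q\in F$ be the monomials in $f$ corresponding to a basis of the second summand. The equations of $X_0$ are homogeneous for the weights, so
$$X_0\cap\mathbb G_m^N=Z\times\mathbb G_m^q,\qquad Z=\operatorname{Spec}k[M_0]/I$$
for an ideal $I$.

Let $\pi:k[M_0]\to\mathcal O_F$ send $\alpha$ to $f^\alpha$. Dividing an equation of $X$ by one of its monomials of largest weight shows that
$$\pi(I)\subset\sum_{|s^\gamma|<1}s^\gamma\,\pi(k[M_0]).\tag{6.3}$$
So the reduction of $\pi$ defines a point $z\in Z$. By the choice of $V$, its residue field $\kappa(z)$ has transcendence degree $e-q$. Let $S=\overline{\{z\}}\times\mathbb G_m^q$, a subvariety of $X_0$ of dimension $e$.

The variety $S$ lies in no hyperplane. Indeed, its ideal is homogeneous for the weights, and a nonzero linear form of a single weight vanishing on $S$ would contradict (6.2). Since $k$ is perfect, $S$ is geometrically reduced, so $S(\bar k)$ spans $\mathbb P^N_{\bar k}$.

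*Step 2: a multiplicity bound.* Let $\mu$ be the multiplicity along $S$ of the $d$-dimensional cycle of $X_0$. Equivalently, $\mu$ is the Hilbert–Samuel multiplicity in dimension $\delta$ of $\mathcal O_{Z,z}$, a ring of dimension at most $\delta$. We claim that $\mu\le(d+1)!$.

Work over $\bar k$, and choose coordinates in which all $N+1$ coordinate points lie on $S$. At each of them the $d$-dimensional multiplicity of $X_0$ is at least $\mu$. Degenerate $X_0$ to a monomial subscheme by a general one-parameter subgroup of the diagonal torus. This subgroup fixes the coordinate points. By semicontinuity, their multiplicities on the limit are still at least $\mu$.

The $d$-dimensional cycle of the limit is a sum of $D$ coordinate $d$-planes. Each of these contains exactly $d+1$ coordinate points. Hence $(N+1)\mu\le(d+1)D$, and (6.1) proves the claim.

*Step 3: the coordinates.* Choose $s_{q+1},\dots,s_e\in\pi(k[M_0])$ whose residues form a separating transcendence basis of $\kappa(z)$. Put $L=k(s_1,\dots,s_e)$. Then $a(L)=e$, and $\kappa(z)$ is finite separable over the residue field $l$ of $L$.

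Let $B$ be the $\mathcal O_L$-algebra generated by $\pi(k[M_0])$. It is of finite type and has fraction field $F$. Let $\mathfrak q\subset B$ be the centre of the valuation, let $\mathfrak m_L$ be the maximal ideal of $\mathcal O_L$, and put $\overline B=B_{\mathfrak q}/\mathfrak m_LB_{\mathfrak q}$. By (6.3), $\overline B$ is a quotient of $\mathcal O_{Z,z}$.

The special fibre of an irreducible dominant scheme of finite type over a valuation ring is equidimensional, of the dimension of the generic fibre [EGA IV, 14.3.10]. Since $\mathfrak q$ is a closed point of the special fibre, $\overline B$ is equidimensional of dimension $\delta$. Its multiplicity $\mu'$ satisfies $\mu'\le\mu<p$.

The projectivized tangent cone of $\overline B$ is equidimensional, of dimension $\delta-1$ and degree $\mu'$. Its Chow form has degree less than $p$ in each variable, so it does not vanish at all $\mathbb F_p$-points. Hence there are $\delta$ linear forms over $\kappa(z)$ with no common zero on the projectivized tangent cone. Up to unit factors, they lift to $y_1,\dots,y_\delta\in\mathfrak q$. The images of the $y_j$ generate a reduction of the maximal ideal of $\overline B$. That is, they generate a parameter ideal over which the maximal ideal is integral, so its multiplicity is $\mu'$.

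The map $\mathcal O_L[Y]\to B$, $Y_j\mapsto y_j$, is quasi-finite at $\mathfrak q$, and hence at the generic point. So $x=(s,y)$ is a transcendence basis of $F$. Put $F_0=k(x)$.

*Step 4: the local degree.* Let $C$ and $B'$ be the strict henselizations of $\mathcal O_L[y]$ and $B$ at the centres. Then $C$ is a domain and $B'$ is finite over $C$.

The ring $C/\mathfrak m_LC$ is the strict henselization of $l[Y]$ at the origin, and $B'/\mathfrak m_LB'$ is the strict henselization of $\overline B$. They have the same residue field. So the rank of the second over the first is the multiplicity of $(y)$ in $\overline B$, namely $\mu'$. Nakayama's lemma at the prime $\mathfrak m_LC$ now shows that $B'\otimes_C\operatorname{Frac}C$ has dimension at most $\mu'$.

Let $K$ be the absolute inertia field of $F_0$. The valuation rings of $K$ and $KF$ are strictly henselian, so there are compatible maps $C\to K$ and $B'\to KF$. The first is injective, because $C$ is a domain algebraic over $\mathcal O_L[y]$. The $K$-span of the image of $B'$ is a domain of dimension at most $\mu'$ over $K$. It is therefore a field, and it contains $F$. Thus
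$$[KF:K]\le\mu'<p.$$
As $K/F_0$ is separable, it follows that $F/F_0$ is separable. It also follows that $\widehat F$ has degree less than $p$ over the maximal unramified subextension of $\widehat F/\widehat F_0$. So this extension is tame. ∎

## 7. Proof of the main results

*Proof of Theorem 1.1.* We show by induction on $d$ that every valued function field of dimension $d$ with $(d+1)!<p$ satisfies (U).

This holds for Abhyankar fields, and in particular for $d=1$. Otherwise choose $x_1,\dots,x_d$ as in Proposition 6.1. Since $e\le d-1$, we have
$$a(k(x_1,\dots,x_{d-1}))=e=a(k(x_1,\dots,x_d)).$$
By Proposition 5.2 and the induction hypothesis, $k(x_1,\dots,x_d)$ satisfies (U). By Proposition 3.2, so does $F$.

Proposition 2.4 now proves the theorem for all rank one valuations in dimensions at most $d$. Apply the reduction to rank one to the class of local domains essentially of finite type over $k$ whose fraction fields have dimension at most $d$. For an arbitrary $v$, start with the local ring at the centre of $v$ of a model $A\subset\mathcal O_v$ containing $\Sigma$. We obtain a regular local ring of $F$, dominated by $\mathcal O_v$, in which $\Sigma$ is monomial. Since $k$ is perfect, it is a local ring of a smooth affine variety. ∎

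*Proof of Corollary 1.2.* Part (1) follows by taking for $\Sigma$ the nonzero generators of a given finitely generated subalgebra of $\mathcal O_v$ and shrinking the variety. For (2), take étale coordinates at the centre of $v$, as in the proof of inertial generation in [KK09].

For (3), by part (1) each valuation centred on $X$ has a centre on a smooth affine variety mapping birationally to $X$. The valuations with a centre on a given such variety form an open subset of the Riemann–Zariski space of $X$, and that space is quasi-compact. ∎

**Remark.** The bound $p>(d+1)!$ is used only in Proposition 6.1. The rest of the proof needs only $p>d$. So for $p>d$, Theorem 1.1 holds as soon as all non-Abhyankar rank one valued function fields of dimension at most $d$ admit a tame projection as in that proposition. This is a converse, in that range, to the theorem of [KK09] that smooth local uniformization eliminates ramification.
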